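\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
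\numberwithin{equation}{section}

\begin{document}
\title{Exact branching multiplicities for $\ell$-modular representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a nonarchimedean local field with residue field of order $q$, and let $\ell$ be any prime not dividing $q$. For all irreducible $\ell$-modular representations $\pi$ of $\GL_{n+1}(F)$ and $\sigma$ of $\GL_n(F)$, we compute the dimension of $\Hom_{\GL_n(F)}(\pi,\sigma)$ whenever this space is nonzero. It is a product of intertwining numbers of simple polynomial representations of the algebraic group $\GL_N$, restricted to $\GL_{N-1}$. When $q\equiv 1$ modulo $\ell$ the formula holds without the nonvanishing hypothesis, and gives the complete branching law.
\end{abstract}

\maketitle

\section{Introduction}

The {\em multiplicity one theorem} is the basic fact about restriction from $\GL_{n+1}(F)$ to $\GL_n(F)$, for $F$ a nonarchimedean local field. Proved by Aizenbud, Gourevitch, Rallis and Schiffmann~\cite{AGRS} (see~\cite{AAG} for $F$ of positive characteristic), it says that $\Hom_{\GL_n(F)}(\pi,\sigma)$ has dimension at most one for irreducible smooth complex representations $\pi$ and $\sigma$. It is the starting point of the local Gan--Gross--Prasad problem~\cite{GGP}, and Chan~\cite{C2} has described the pairs for which the space is nonzero.

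Over an algebraically closed field of characteristic $\ell$, prime to the order $q$ of the residue field of $F$, the irreducible representations are classified~\cite{V,MS2}, but the multiplicity one theorem is false. In~\cite{SV}, S\'echerre and Venketasubramanian study the case of trivial $\sigma$. For $q\not\equiv1$ modulo $\ell$ they find all $\pi$ for which the space is nonzero. For $q\equiv 1$ they settle the case $n=1$, show that the space can be two-dimensional, and leave the classification open for larger $n$. For generic $\pi$ and $\sigma$, the zeta integrals of Kurinczuk and Matringe~\cite{KM} provide one nonzero homomorphism. This leaves the question of what the multiplicities actually are. We know of no formula for them in the literature, even a conjectural one.

The closest earlier work concerns a different problem. Droschl~\cite{Dr} has expressed the multiplicities in the $\ell$-modular theta correspondence of type II through the action of symmetric groups on partial permutations. In the range where the symmetric groups have semisimple representation theory, his numbers reappear below.

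In this paper we determine all the nonzero multiplicities, with no restriction on $\ell$, $n$, $\pi$ or $\sigma$. Let $\nu=|\det|$. An irreducible representation $\pi$ determines a partition $\lambda_\rho(\pi)$ for each $\rho$ in a certain set of cuspidal representations satisfying $\nu\rho\cong\rho$. For a partition $\lambda$, let $L(\lambda)$ be the simple module of highest weight $\lambda$ for the algebraic group $\GL_N$ in characteristic $\ell$, with $N$ large. We show (Theorem~\ref{thm:main}) that $\Hom_{\GL_n(F)}(\pi,\sigma)$ is either zero or of dimension
$$\prod_\rho\dim\Hom_{\GL_{N-1}}\bigl(L(\lambda_\rho(\pi)),\,L(\lambda_\rho(\nu^{-1/2}\sigma))\bigr).$$
When $q\equiv1$ modulo $\ell$ this product is always the dimension, so it also decides which $\sigma$ occur (Corollary~\ref{cor:one}). For other $q$, nonvanishing depends in addition on a factor equal to $0$ or $1$, for which we do not give a general criterion. When $n+1<e\ell$, with $e$ the order of $q$ modulo $\ell$, each term of the product has an elementary closed form (Proposition~\ref{prop:count}). The same is true for every $\ell$ when $\pi$ and $\sigma$ are generic (Example~\ref{ex:generic}).

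The method of~\cite{AGRS} is designed to prove uniqueness, and we do not use it. Instead, in section~\ref{sec:RS} we separate the cuspidal representations fixed by $\nu$ from the others, by restricting to an open orbit. For the former, we show in sections~\ref{sec:families} and~\ref{sec:polynomial} that every layer of the Bernstein--Zelevinsky filtration contributes in full, and that degenerate Whittaker spaces turn derivatives into restriction from $\GL_N$ to $\GL_{N-1}$. For the latter, we identify in section~\ref{sec:wheel} the coinvariants of a projective family with an explicit ideal of Laurent polynomials, and prove that this ideal has multiplicity-free cosocle over two affine Hecke algebras.

Several of our tools come from elsewhere. The passage between different ranks by auxiliary induction is used in~\cite{GGP,C1}, and the comparison of left and right derivatives in~\cite{CS2}. Projective families whose top derivative is invertible over their ring of parameters are used in~\cite{H}, and the Hecke action on top derivatives is computed over $\mathbb C$ in~\cite{CS1}. The link between Whittaker spaces and Schur algebras is familiar for finite general linear groups~\cite{BDK}. The vanishing conditions and the product of section~\ref{sec:wheel} are modeled on the shuffle algebras of Feigin and Odesskii~\cite{FO}.

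\section{Cuspidal representations and their Hecke algebras} \label{sec:cuspidal}

We begin with notation and with the results we need from~\cite{MS1,MS2}. Let $\fp$ be the maximal ideal of the ring of integers of $F$, let $\varpi$ be a uniformizer, and put $G_n=\GL_n(F)$. Let $R$ be an algebraically closed field of characteristic $\ell>0$, with $\ell\nmid q$, and fix $q^{1/2}\in R$. Write $v=\operatorname{val}\circ\det$, so that $\nu=q^{-v}$. Representations are smooth and over $R$, and those of $G_n$ are said to have degree $n$. Cuspidal representations are irreducible. We write $\times$ and $r_\alpha$ for normalized induction and Jacquet functors along block upper triangular subgroups, and $\cInd$ for unnormalized compact induction. We freely use the geometric lemma and the theory of derivatives~\cite{BZ,V}, second adjointness~\cite{D}, and the block decomposition~\cite{SS}.

Let $\Wh(\pi)$ be the coinvariants of $\pi$ for a generic character $\psi$ of the upper unitriangular group $U_n$. The functor $\Wh$ is exact and takes $\times$ to $\otimes$. On an irreducible $\pi$ it has dimension at most one, and $\pi$ is {\em generic} if it is nonzero. Cuspidal representations are generic, as are contragredients of generic ones. We index the right and left derivatives by their degree:
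$$\pi^{[j]}=(1\otimes\Wh)\,r_{j,n-j}\pi,\qquad {}^{[j]}\pi=(\Wh\otimes1)\,r_{n-j,j}\pi.$$
A {\em line} is a set $\{\nu^i\rho: i\in\mathbb Z\}$ with $\rho$ cuspidal, and $\rho$ is {\em $\nu$-stable} if $\nu\rho\cong\rho$.

\begin{theorem}[\cite{MS2}] \label{thm:classification}
Irreducible representations have unique cuspidal and supercuspidal supports. Moreover:
\begin{enumerate}
\item A product of irreducible representations whose cuspidal supports lie in distinct lines is irreducible and independent of the order of the factors. Every irreducible representation is uniquely such a product.
\item For each line $\mathfrak o$ of supercuspidal representations, the generic constituent $\rho_{\mathfrak o}$ of the product of the members of $\mathfrak o$ is cuspidal. Every cuspidal representation that is not supercuspidal is a constituent of a power $\rho_{\mathfrak o}^{\times w}$.
\end{enumerate}
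\end{theorem}

Let $\CS$ be the set of the representations $\rho_{\mathfrak o}$. For $\rho\in\CS$, let $\CA_\rho$ be the set of cuspidal constituents of powers of $\rho$. A product of cuspidal representations has a unique generic constituent, so the sets $\CA_\rho$ partition the $\nu$-stable cuspidal representations. By the geometric lemma, every constituent of every Jacquet module of $\rho^{\times w}$ has cuspidal support in $\CA_\rho$. Each irreducible $\pi$ is therefore uniquely a product
\begin{equation} \label{eq:factor}
\pi=\pi_0\times\prod_{\rho\in\CS}\pi_\rho,
\end{equation}
where $\pi_\rho$ is a constituent of some $\rho^{\times w}$, with $w\geq0$, and the cuspidal support of $\pi_0$ has no $\nu$-stable member.

\begin{definition} \label{def:partition}
Let $\rho$ have degree $d$. For a sequence $\alpha$ of nonnegative integers with sum $w$, put $\Wh_\alpha=(\Wh\otimes\dots\otimes\Wh)\,r_{d\alpha}$. We let $\lambda_\rho(\pi)$ be the lexicographically largest $\alpha$ with $\Wh_\alpha(\pi_\rho)\neq0$.
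\end{definition}

Theorem~\ref{thm:schur} will show that $\lambda_\rho(\pi)$ is a partition, and that it determines $\pi_\rho$.

Now let $\rho$ be any cuspidal representation, of degree $d$. Write $\rho=\cInd_{\mathbf K}^{G_d}\tau$ for an extended maximal simple type $(\mathbf K,\tau)$. Let $v(\mathbf K)=t\mathbb Z$, with $t>0$, and let $K$ be the kernel of $v$ on $\mathbf K$. Put
$$\CP=\cInd_K^{G_d}\tau=\cInd_{\mathbf K}^{G_d}(\tau\otimes x^{v/t}),\qquad \CP_n=\CP^{\times n},$$
where $x^{v/t}$ has values in $R[x^{\pm1}]$. The faithfully flat base change $x=z^t$ turns $\CP$ into $z^v\rho$. In particular $\Wh(\CP)$ is free of rank one over $R[x^{\pm1}]$.

\begin{theorem} \label{thm:types}
With this notation:
\begin{enumerate}
\item The restriction $\tau|_K$ is irreducible and is intertwined only by $\mathbf K$. The representation $\rho$ is $\nu$-stable if and only if $q^t=1$ in $R$.
\item The ring $\End(\CP_n)$ is the affine Hecke algebra of $\GL_n$ with parameter $q^t$. Its Bernstein generator $x_i$ acts on the $i$th factor, and its $i$th Iwahori--Matsumoto generator acts by a fixed element of $\End(\CP_2)$ on the factors $i$ and $i+1$.
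\item If $\pi$ is irreducible, with cuspidal support consisting of $n$ unramified twists of $\rho$, then $\Hom(\CP_n,\pi)$ is a simple module. The module $\Hom(\CP_n,\rho^{\times n})$ is coinduced from the character $x_i\mapsto1$.
\item If $\rho$ is not $\nu$-stable, then $\CP_n$ is projective.
\end{enumerate}
\end{theorem}
\begin{proof}
The first three claims summarize sections 2 to 4 of~\cite{MS1}, as $\CP_n$ is the compact induction of the simple type that covers $(K,\tau)^{\otimes n}$. For the last, $\tau|_K$ is the tensor product of a $\beta$-extension and a cuspidal representation of a finite group $\GL_f(\mathbb F)$ with $|\mathbb F|^f=q^t$. If $q^t\neq1$ in $R$, the latter has defect zero. Then $\tau|_K$ and $\CP$ are projective, and so is $\CP_n$ by second adjointness.
\end{proof}

\section{Rankin--Selberg coinvariants} \label{sec:RS}

Let $\Omega_n=C_c^\infty(F^n)$, with the action $(g\Phi)(u)=\nu(g)^{1/2}\Phi(ug)$. For $\pi$ and $\sigma$ of degree $n$, put $\Xi=\pi\otimes\sigma\otimes\Omega_n$, and consider the spaces of coinvariants
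$$B(\pi,\sigma)=\Xi_{G_n},\qquad C_j(\pi,\sigma)=(\pi^{[j]}\otimes\sigma^{[j]}\otimes\nu^{1/2})_{G_j}.$$
Here we use $\psi$ for $\pi$ and $\psi^{-1}$ for $\sigma$. Regard $\xi\in\Xi$ as a function from $F^n$ to $\pi\otimes\sigma$, and let $\epsilon=(0,\dots,0,1)$. For $j<n$, let $\xi_j(g)$ be the image of $(g\xi)(\epsilon)$ in $C_j$, and let $H_j=G_jU_n$, with $G_j$ in the upper left corner.

\begin{proposition} \label{prop:layers}
There is a functorial filtration $0=\Xi_{-1}\subseteq\Xi_0\subseteq\dots\subseteq\Xi_n=\Xi$ with $(\Xi_j/\Xi_{j-1})_{G_n}\cong C_j$. For $j<n$ and $\xi\in\Xi_j$, the function $\xi_j$ has compact support modulo $H_j$, and the isomorphism takes $\xi$ to $\int_{H_j\backslash G_n}\xi_j$. If $B_j$ is the image of $\Xi_j$ in $B(\pi,\sigma)$, we thus have surjections
\begin{equation} \label{eq:layer}
C_j\rightarrow B_j/B_{j-1}.
\end{equation}
They are bijective if $\sigma$ is projective.
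\end{proposition}
\begin{proof}
Let $M$ be the stabilizer of $\epsilon$. The functions vanishing at zero form the subrepresentation $\Xi_{n-1}=\cInd_M^{G_n}(\nu^{1/2}\pi)\otimes\sigma$, with quotient $\pi\otimes\sigma\otimes\nu^{1/2}$. The Bernstein--Zelevinsky filtration of $\pi|_M$ gives the other steps, with
$$\Xi_j/\Xi_{j-1}=\cInd_{H_j}^{G_n}\bigl(\nu^{(n-j+1)/2}\pi^{[j]}\otimes\psi\otimes\sigma\bigr).$$
The modulus character of $H_j$ is $\nu^{n-j}$, so integration identifies the coinvariants with $C_j$. If $\sigma$ is projective, the functor $(-\otimes\sigma)_{G_n}$ is exact.
\end{proof}

Next let $\pi_1,\sigma_1$ have degree $a$, and $\pi_2,\sigma_2$ degree $b$. Here we allow coefficients in a commutative $R$-algebra $\Lambda$, and form tensor products over $\Lambda$. For $1\leq j\leq\min(a,b)$, consider the following representations of $G_j$:
$$X_j=r_{j,a-j}\pi_1\otimes r_{j,b-j}\sigma_2\otimes\nu^{1/2},\qquad Y_j=r_{b-j,j}\pi_2\otimes r_{a-j,j}\sigma_1\otimes\nu^{-1/2}.$$
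We identify the center of $G_j$ with $F^\times$.

\begin{proposition} \label{prop:open}
There is a functorial map
$$\theta:B(\pi_1,\sigma_1)\otimes B(\pi_2,\sigma_2)\rightarrow B(\pi_1\times\pi_2,\sigma_2\times\sigma_1)$$
with the following properties.
\begin{enumerate}
\item For each $X_j$ and each $Y_j$, choose an element of $\Lambda$ that kills its $G_j$-coinvariants. The product of these elements kills the cokernel of $\theta$.
\item For each $X_j$ and each $Y_j$, choose an element of $\Lambda[F^\times]$ that kills it. The product of the augmentations of these elements kills the kernel and the cokernel of $\theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $n=a+b$ and $V=F^n$. The representation $\Xi$ for the two products consists of the compactly supported sections of a sheaf on the space of triples $(V_1,V_2,u)$, where $V_1,V_2\subseteq V$ have dimensions $a,b$ and $u\in V$. Here $\pi_1,\pi_2,\sigma_1,\sigma_2$ are representations of the general linear groups of $V/V_2$, $V_2$, $V_1$ and $V/V_1$, respectively. The locus $V=V_1\oplus V_2$ is open, and the coinvariants of the sections supported on it form the source of $\theta$.

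Stratify the complement by $j=\dim V_1\cap V_2>0$ and by whether $u$ lies in $V_1+V_2$. The stabilizer $\Gamma$ of $(V_1,V_2)$ has reductive quotient
$$L=\GL(V/(V_1+V_2))\times G_{a-j}\times G_{b-j}\times\GL(V_1\cap V_2).$$
By Shapiro's lemma and the exactness of unipotent coinvariants, the smooth $G_n$-homology of the sections on a stratum is $H_*(L,\Sigma)$. Here $\Sigma$ is obtained from the sections over the pair $(V_1,V_2)$ by twisting by $\delta_\Gamma^{-1}$ and taking coinvariants for the unipotent radical of $\Gamma$.

Consider the stratum $u\in V_1+V_2$. The subgroup of $\Gamma$ acting trivially on $V_1+V_2$ acts trivially on $\pi_2$ and $\sigma_1$, and by $\nu^{1/2}$ on functions of $u$. Its unipotent radical produces the Jacquet modules of $\pi_1$ and $\sigma_2$ in $X_j$. On the first factor of $L$ the various modulus characters contribute $\nu$ to the power
$$\tfrac12\bigl(b+a+(a-j)+(b-j)\bigr)-(n-j)=0.$$
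As a representation of this factor, $\Sigma$ is thus a quotient of a sum of copies of $X_j$.

On the other stratum, the normal subgroup $\Hom(V/(V_1+V_2),V_1\cap V_2)$ of $\Gamma$ acts only on $u$. Its coinvariants are given by integration along $V_1\cap V_2$. On the resulting functions, the subgroup acting trivially on $V/(V_1\cap V_2)$ acts by $\nu^{-1/2}$. The modulus characters cancel as before. So, for the last factor of $L$, the representation $\Sigma$ is a quotient of a sum of copies of $Y_j$.

An element of the group algebra of the center of $L$ acts on $H_*(L,\Sigma)$ by its augmentation. Both claims now follow from the long exact sequence in homology.
\end{proof}

We now let the degrees of $\pi$ and $\sigma$ differ. Each representation we need lies in finitely many blocks. Given finitely many of them, fix $s\geq1$ such that $1+\fp^s$, embedded in the center of any factor of a Levi subgroup, acts trivially on their Jacquet modules. By {\em auxiliary characters} we mean characters of $F^\times$ that are nontrivial on $1+\fp^s$ and have pairwise distinct conductors. For such a character $\chi$, the geometric lemma and the block decomposition give a functorial isomorphism $\pi\times\chi\cong\chi\times\pi$.

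Suppose we multiply our representations by auxiliary characters. Each of $X_j$, $Y_j$ and $\pi^{[j]}\otimes\sigma^{[j]}$ then becomes a direct sum, indexed by the set of auxiliary characters assigned to $G_j$. When this set is nonempty, the subgroup $1+\fp^s$ of the center of $G_j$ acts by a nontrivial character. Such a summand has no coinvariants, and is killed by an element of $R[F^\times]$ of augmentation one. In particular, Proposition~\ref{prop:open} gives $B(\pi,\sigma)\cong B(\pi\times\chi,\chi'\times\sigma)$, even when $\pi$ and $\sigma$ already have auxiliary factors.

We may therefore define $B(\pi,\sigma)$ in arbitrary degrees, by adding auxiliary factors until the degrees agree. By the previous paragraph, both propositions remain true with the same $C_j$, $X_j$ and $Y_j$; these are zero when $j$ exceeds one of the degrees involved. As $B$ is symmetric and only one of its arguments needs auxiliary factors, we can take the maps~\eqref{eq:layer} to be bijective when $\pi$ and $\sigma$ are both projective.

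For $\pi$ and $\sigma$ of finite length, put
$$\sigma'=\nu^{-1/2}\sigma^\vee,\qquad\mult(\pi,\sigma)=\dim B(\pi,\sigma').$$
This is finite by Proposition~\ref{prop:layers}. In equal degrees it is the dimension of $\Hom_{G_n}(\pi\otimes C_c^\infty(F^n),\sigma)$.

\begin{lemma} \label{lemma:corank}
If $\pi$ has degree $n+1$ and $\sigma$ has degree $n$, then $\dim\Hom_{G_n}(\pi,\sigma)=\mult(\pi,\nu^{-1/2}\sigma)$.
\end{lemma}
\begin{proof}
We must compute $B(\pi,\chi\times\sigma^\vee)$ for an auxiliary $\chi$. The corresponding $\Xi$ lives on the space of pairs consisting of a hyperplane and a vector. The pairs in which the vector is outside the hyperplane form an open orbit with stabilizer $G_n$, which contributes $(\pi\otimes\sigma^\vee)_{G_n}$. The complement has no homology, by the argument of Proposition~\ref{prop:open}: the subgroup $1+\fp^s$ of the factor $G_1$ acts there through $\chi$.
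\end{proof}

\begin{proposition} \label{prop:factor}
Let $\CA$ be a union of lines. Let $\pi_1,\sigma_1$ be irreducible, with cuspidal supports disjoint from $\CA$. Let $\pi_2,\sigma_2$ have finite length, and suppose that all constituents of all their Jacquet modules have cuspidal support in $\CA$. Then
$$\mult(\pi_1\times\pi_2,\sigma_2\times\sigma_1)=\mult(\pi_1,\sigma_1)\mult(\pi_2,\sigma_2).$$
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:open} to the pairs $(\pi_i,\sigma_i')$. Suppose $X_j$ has a nonzero invariant linear form. Filtering the Jacquet module of $\sigma_2'$, we obtain a nonzero $G_j$-map from the Jacquet module of $\pi_1$ to an irreducible $\omega$ with cuspidal support in $\CA$. That Jacquet module then has an irreducible quotient of the form $\omega\otimes\omega_1$, contrary to the hypothesis on $\pi_1$. The same reasoning applies to $Y_j$ and $\sigma_1$. So $\theta$ is surjective, which gives one inequality.

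For the other, give each pair equal degrees by adding auxiliary factors. Then twist $\pi_2$ by $z^v$ and $\sigma_2'$ by $z^{-v}$, over $\Lambda=R[z^{\pm1}]$. The source of $\theta$ becomes a free $\Lambda$-module whose rank is the right hand side. Each $X_j$ and $Y_j$ is killed by an element $f(z^{\pm j}[\varpi])$, for a nonzero polynomial $f$ over $R$, and this element has nonzero augmentation. Hence a nonzero element of $\Lambda$ kills the kernel and cokernel of $\theta$. The target of $\theta$ modulo torsion is then free of the same rank, so the fiber of the target at $z=1$ has at least this dimension.
\end{proof}

\section{Universal families and their zeta integrals} \label{sec:families}

Fix a cuspidal $\rho$ of degree $d$, let $\CP$ be as in section~\ref{sec:cuspidal}, and let $\CP'=\cInd_K^{G_d}\tau^\vee$ be the corresponding family for $\rho^\vee$. By Mackey's formula and Theorem~\ref{thm:types}(1), we can write $\End(\CP')=R[y^{\pm1}]$ in such a way that
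\begin{equation} \label{eq:pairing}
\begin{split}
(\CP\otimes\CP'\otimes\nu^{1/2})_{G_d}&\cong R[x^{\pm1},y^{\pm1}]/(x-y),\\
(\CP\otimes\CP'\otimes\nu^{-1/2})_{G_d}&\cong R[x^{\pm1},y^{\pm1}]/(y-Qx),
\end{split}
\end{equation}
where $Q=q^{\pm t}$. If $\rho_c$ is the fiber of $\CP$ at $x=c$, then $\rho_c'$ is the fiber of $\CP'$ at $y=c$. Put
$$\CB=\CB_{n,m}=B(\CP_n,\CP'_m),\qquad A=R[x_1^{\pm1},\dots,x_n^{\pm1},y_1^{\pm1},\dots,y_m^{\pm1}].$$
We number the factors of $\CP_n$ from left to right, and those of $\CP'_m$ {\em from right to left}. For a bijection $f$ from a subset of $\{1,\dots,n\}$ to a subset of $\{1,\dots,m\}$, let $\fq_f$ be the prime ideal of $A$ generated by the elements $x_i-y_{f(i)}$.

\begin{lemma} \label{lemma:matchings}
The module $C_i(\CP_n,\CP'_m)$ vanishes unless $d$ divides $i$, and $C_0\cong A$. The module $C_{jd}$ has a filtration whose graded pieces are quotients of the modules $A/\fq_f$, one for each bijection $f$ between subsets of size $j$. If $\rho$ is not $\nu$-stable, the graded pieces are the modules $A/\fq_f$ themselves.
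\end{lemma}
\begin{proof}
By the Leibniz rule, $\CP_n^{[i]}$ vanishes unless $i=jd$. In that case it is filtered by copies of $\CP_j\otimes\Wh(\CP_{n-j})$, one for each subset of size $j$. The same holds for $\CP'_m$. Frobenius reciprocity gives
$$(\CP_j\otimes\CP_j'\otimes\nu^{1/2})_{G_{jd}}=(\CP^{\otimes j}\otimes r_{d,\dots,d}\CP'_j\otimes\nu^{1/2})_{G_d^j},$$
and this Jacquet module is filtered by the $j!$ permutations of $(\CP')^{\otimes j}$. Now use~\eqref{eq:pairing} and the right exactness of coinvariants. If $\rho$ is not $\nu$-stable, all these filtrations have projective graded pieces, so coinvariants are exact on them.
\end{proof}

For $\pi,\sigma$ of the same degree $k$ and $\xi\in\Xi$, put
$$I_i(\xi)=\int_{U_k\backslash\{g\,:\,v(g)=i\}}\xi_0(g)\,dg\ \in\ \Wh(\pi)\otimes\Wh(\sigma).$$
By the usual support property of Whittaker functions~\cite{JPS,KM}, the integrand has compact support, and vanishes for $i\ll0$. The series $\sum_iI_i(\xi)z^i$ is the Rankin--Selberg zeta integral. The next result is a version for families of the fact, due to Kurinczuk and Matringe~\cite{KM}, that $\nu$-stable cuspidal representations have trivial $L$-factors.

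\begin{proposition} \label{prop:no pole}
Suppose $\rho$ is $\nu$-stable. Let $\pi$ and $\sigma$ be subquotients of direct sums of copies of $\CP_n$ and of $\CP'_m$, respectively, and add auxiliary factors to the one of smaller degree. Then for each $\xi$, all but finitely many $I_i(\xi)$ vanish. Hence $Z=\sum_iI_i$ is a functorial invariant map from $\Xi$ to $\Wh(\pi)\otimes\Wh(\sigma)$.
\end{proposition}
\begin{proof}
As $\Wh$ is exact, we may take $\pi=\CP_n$ and $\sigma=\CP_m'$. By symmetry assume $n\geq m$. The module $B(z^v\CP_n,\CP'_m)$ is the base change of $\CB$ along the flat map $A\rightarrow A[z^{\pm1}]$ that takes $x_i$ to $z^tx_i$. The zeta integral is an $A[z^{\pm1}]$-linear map from this module to the domain $A((z))$, and on $C_0=A[z^{\pm1}]$ it is the inclusion. So the submodule $B_0$ of $\CB$ is free of rank one, and $\CB$ has rank one by Lemma~\ref{lemma:matchings}. It suffices to show that $\CB$ is the sum of $B_0$ and its torsion submodule.

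Since $A$ is normal, we can check this at primes $\fq$ of height one. By Lemma~\ref{lemma:matchings} we need only consider $\fq=(x_i-y_j)$, and there $\CB/B_0$ has length at most one. It is thus enough to show that $\CB_\fq$ has nonzero torsion. This will follow if its fiber has dimension at least two.

Over an algebraic closure of the residue field of $\fq$, Proposition~\ref{prop:factor} shows that this dimension is $\mult(\pi_1,\sigma_1)\mult(\rho_c,\rho_c)$. Here $c$ is the common value of $x_i$ and $y_j$, and $\pi_1,\sigma_1$ are the products of the remaining twists of $\rho$, which lie in distinct lines. The first factor is nonzero, being the dimension of a fiber of the finitely generated module $\CB_{n-1,m-1}$ of rank one. The second is at least two: evaluation at zero and integration map $C_c^\infty(F^d)$ onto $1\oplus\nu^{-1}$, and $\nu^{-1}\rho_c\cong\rho_c$.
\end{proof}

\section{Polynomial representations} \label{sec:polynomial}

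In this section $\rho$ is $\nu$-stable. Put $\Pi_w=\rho^{\times w}$, and let $\CC_w$ be the full subcategory of subquotients of finite direct sums of copies of $\Pi_w$. We write $\fS_\alpha$ for a Young subgroup of the symmetric group $\fS_w$. (A similar action to the following one, on products of trivial representations, is used in~\cite{Dr}.)

\begin{lemma} \label{lemma:split}
The groups $\fS_w$ act on the representations $\Pi_w$, compatibly with products and trivially on $\Wh(\Pi_w)$, in such a way that for each $\alpha$ the natural map
$$r_{d\alpha}\Pi_w\rightarrow\Coind_{\fS_\alpha}^{\fS_w}(\Pi_{\alpha_1}\otimes\dots\otimes\Pi_{\alpha_N})$$
is an isomorphism.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:types}, $\End(\CP_w)$ is the group algebra of $\mathbb Z^w\rtimes\fS_w$. Thus $\fS_w$ acts on the quotient $\Pi_w$ of $\CP_w$ by the elements $x_i-1$, and part (3) of that theorem shows that $\End(\Pi_w)=R[\fS_w]$. After twisting by the sign character if necessary, the action on the line $\Wh(\Pi_w)$ is trivial. The map in question is induced by the counit of Frobenius reciprocity. Its source and target have the same length, by the geometric lemma, so we need only prove that it is surjective.

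If $\alpha=(1,\dots,1)$, its $w!$ components are maps to an irreducible representation. They are linearly independent, as they correspond to the basis $\fS_w$ of $\End(\Pi_w)$. This proves the claim for such $\alpha$. For general $\alpha$, it follows that the cokernel is killed by the Jacquet functor to $G_d^w$. By second adjointness no irreducible quotient of the target is killed by this functor, so the cokernel is zero.
\end{proof}

For $N\geq w$, let $\Phi_N=\bigoplus_\alpha\Wh_\alpha$, where $\alpha$ runs over the sequences of $N$ nonnegative integers with sum $w$. From now on $\GL_N$ denotes the algebraic group over $R$.

\begin{theorem} \label{thm:schur}
The functor $\Phi_N$ induces an equivalence from $\CC_w$ to the category of finite-dimensional polynomial representations of $\GL_N$ of degree $w$, under which $\Wh_\alpha$ is the weight space of weight $\alpha$. If $\pi\in\CC_w$ and $N>w$, then $\pi^{[jd]}$ and ${}^{[jd]}\pi$ lie in $\CC_j$, and $\Phi_{N-1}$ takes each of them to the part of degree $j$ in $\Phi_N(\pi)|_{\GL_{N-1}}$.
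\end{theorem}
\begin{proof}
The functor $\Phi_N$ is exact. It is also faithful, since each irreducible object has a Jacquet module with a cuspidal, hence generic, quotient. Its endomorphism algebra $E$ embeds in $\End(\Phi_N(\Pi_w))$, and $\Phi_N$ identifies $\CC_w$ with the category of finite-dimensional $E$-modules (\cite{EGNO}, Theorem 1.10.1). By Lemma~\ref{lemma:split},
$$\Phi_N(\Pi_w)=\bigoplus_\alpha\Coind_{\fS_\alpha}^{\fS_w}R=(R^N)^{\otimes w}.$$
So $E$ is contained in the Schur algebra $\End_{\fS_w}((R^N)^{\otimes w})$, and we must prove equality. The Schur algebra is generated by the projections to weight spaces, which lie in $E$, and the divided powers of the Chevalley generators (\cite{CL}, Theorem 3.1).

Apply $\Wh$ to the unit of Frobenius reciprocity and to the counit of second adjointness. This gives natural transformations $\Wh\rightarrow\Wh_{(a,b)}$ and $\Wh_{(a,b)}\rightarrow\Wh$. On the induced representation $\Pi_{a+b}$ the unit is injective and the counit is surjective. So there the two transformations are nonzero $\fS_{a+b}$-maps between $R$ and the permutation module on $\fS_{a+b}/\fS_{(a,b)}$. After rescaling, they are the inclusion of the constants and the sum. We apply them to individual blocks of a Jacquet module. The composite
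$$\Wh_{(\dots,a,c+b,\dots)}\rightarrow\Wh_{(\dots,a,c,b,\dots)}\rightarrow\Wh_{(\dots,a+c,b,\dots)}$$
then acts on $(R^N)^{\otimes w}$ as the $c$th divided power of a raising generator. The lowering generators arise in the same way. This proves the equivalence.

The derivatives lie in $\CC_j$ by Lemma~\ref{lemma:split}. We have $\Wh_\alpha(\pi^{[jd]})=\Wh_{(\alpha,w-j)}(\pi)$ and $\Wh_\alpha({}^{[jd]}\pi)=\Wh_{(w-j,\alpha)}(\pi)$, compatibly with the transformations just constructed. As the upper left and lower right copies of $\GL_{N-1}$ are conjugate, the last claim follows.
\end{proof}

In particular $\Phi_N(\pi_\rho)$ is the simple module of highest weight $\lambda_\rho(\pi)$.

\begin{theorem} \label{thm:stable}
Let $\pi\in\CC_w$ and $\sigma\in\CC_{w'}$, and let $N>w,w'$. Then
$$\mult(\pi,\sigma)=\dim\Hom_{\GL_{N-1}}(\Phi_N(\pi),\Phi_N(\sigma)).$$
\end{theorem}
\begin{proof}
We first show that the maps~\eqref{eq:layer} for $(\pi,\sigma')$ are injective. Add auxiliary factors to the representation of smaller degree, and let $n$ be the common degree. The claim is clear for $j=n$, so let $j<n$ be a multiple of $d$. Put $k=n-j$, and let $P$ be the parabolic subgroup of type $(j,k)$.

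Given $\xi\in\Xi$, restrict it to $0\oplus F^k$ and project its values to $r_{j,k}\pi\otimes r_{j,k}\sigma'$, keeping the summand in which all auxiliary characters are assigned to $G_k$. By Lemma~\ref{lemma:split}, Proposition~\ref{prop:no pole} applies to these Jacquet modules, viewed as representations of $G_k$. Applying $Z$ and passing to $G_j$-coinvariants gives an element $\zeta(\xi)$ of $C_j$. Since $Z$ is $G_k$-invariant and functorial, we have $\zeta(h\xi)=\delta_P(h)\zeta(\xi)$ for $h\in P$. Therefore
$$\xi\mapsto\int_{P\backslash G_n}\zeta(g\xi)\,dg$$
factors through $B(\pi,\sigma')$. For $\xi\in\Xi_j$, integration in stages shows that this is $\int_{H_j\backslash G_n}\xi_j$, for suitably normalized measures. The map therefore kills $B_{j-1}$ and gives a left inverse of~\eqref{eq:layer}. We conclude that
$$\mult(\pi,\sigma)=\sum_j\dim C_j=\sum_j\dim\Hom_{G_j}\bigl(\pi^{[j]},((\sigma^\vee)^{[j]})^\vee\bigr).$$

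The exact functors $\omega\mapsto\Wh(\omega)$ and $\omega\mapsto\Wh(\omega^\vee)^*$ on any $\CC_a$ are isomorphic, since both are represented by the projective cover of the generic simple object. Also, the contragredient of a Jacquet module of $\sigma^\vee$ is the opposite Jacquet module of $\sigma$. Apply the first fact to the invariants of the latter under open pro-$p$ subgroups of $G_j$. By functoriality we get $((\sigma^\vee)^{[j]})^\vee\cong{}^{[j]}\sigma$. The result now follows from Theorem~\ref{thm:schur}.
\end{proof}

\section{Wheel ideals} \label{sec:wheel}

We now suppose that $\rho$ is not $\nu$-stable, so that $Q\neq1$. We will describe $\CB_{n,m}$ as an ideal of $A$, and we study this ideal first.

Let $s_i$ exchange $x_i$ and $x_{i+1}$, and consider the Demazure--Lusztig operators
$$T_i=(x_i-Qx_{i+1})\partial_i-1,\qquad\partial_if=\frac{f-s_if}{x_i-x_{i+1}}.$$
Together with the $x_i^{\pm1}$ they generate the affine Hecke algebra $\CH_n$ with parameter $Q$. We use the standard formula for its symmetrizers:
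$$S_k:=\sum_{w\in\fS_k}T_w=\Delta_k\partial_{[k]},$$
where
$$\Delta_k=\prod_{i<j\leq k}(x_i-Qx_j),\qquad\partial_{[k]}f=\sum_{w\in\fS_k}w\Bigl(\frac{f}{\prod_{i<j\leq k}(x_i-x_j)}\Bigr).$$
The image of $S_k$ thus consists of the products of $\Delta_k$ with the Laurent polynomials symmetric in $x_1,\dots,x_k$. Define $E_0=1$ and $E_k=1+E_{k-1}T_k$, so that $S_{k+1}=E_kS_k$. Let $Z_k$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_k$, and let $\CL_k=Z_k\otimes\CH_{n-k}$, where the second factor acts on $x_{k+1},\dots,x_n$. This subalgebra of $\CH_n$ commutes with $S_k$.

\begin{lemma} \label{lemma:hecke}
Let $M$ be a simple $\CH_n$-module, and let $V$ be a nonzero $\CL_k$-submodule of $S_kM$. If $k=n$, or if $E_kV=0$, then $V=S_kM$.
\end{lemma}
\begin{proof}
For $a\leq k$ put $V_a=\CL_aV\subseteq S_aM$, so that $M=V_0\supseteq\dots\supseteq V_k=V$. As $S_k=E_{k-1}\cdots E_0$, it suffices to prove that $E_aV_a\subseteq V_{a+1}$ for $a<k$. We use descending induction on $a$.

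The algebra $\CL_a$ is generated, as a right module over $\CL_{a+1}[x_{a+1}^{\pm1}]$, by $1$ and the elements $T_i\cdots T_{a+2}T_{a+1}$. Moving powers of $x_{a+1}$ past $T_{a+1}$, we find that
$$V_a=\CH_{n-a-1}\bigl(R[x_{a+1}^{\pm1}]V_{a+1}+T_{a+1}V_{a+1}\bigr),$$
where the last term is absent if $a+1=n$. Now $E_a$ commutes with $\CH_{n-a-1}$. For $h\in R[x_{a+1}^{\pm1}]$ we can write $h\Delta_{a+1}=S_af$, and then $E_ahS_{a+1}=\partial_{[a+1]}(f)S_{a+1}$. So $E_ah$ acts on $V_{a+1}$ by an element of $Z_{a+1}$. Finally, $E_aT_{a+1}=E_{a+1}-1$ preserves $V_{a+1}$, by hypothesis if $a+1=k$ and by induction otherwise.
\end{proof}

Let $k(M)$ be the largest $k$ with $S_kM\neq0$. The lemma shows that a submodule $V$ as in its statement exists only for $k=k(M)$. It also shows that, for this $k$, the $\CL_k$-module $M^\flat=S_kM$ is simple. So $Z_k$ acts on $M^\flat$ by scalars, and $M^\flat$ is a simple $\CH_{n-k}$-module.

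We let $\CH_n$ act on $A$ through the variables $x$, and $\CH_m$ through the variables $y$, using superscripts to tell them apart.

\begin{definition}
The {\em wheel ideal} $J_{n,m}$ consists of the elements of $A$ that vanish on all the loci
\begin{equation} \label{eq:wheels}
x_i=y_j=Qx_{i'}\quad(i<i'),\qquad\qquad y_j=Qx_i=Qy_{j'}\quad(j<j').
\end{equation}
\end{definition}

This ideal is stable under $\CH_n\otimes\CH_m$. Indeed, given one of the loci, either $x_a-Qx_{a+1}$ vanishes on it, or $s_a$ takes it to another such locus; and $x_a-x_{a+1}$ vanishes identically on none of them. The same holds for $y$.

Divide the $x$ into an initial group $x'$ and a final group $x''$, and likewise the $y$. Put
$$f*g=f(x';y')\,g(x'';y'')\prod(x'_i-y''_j)\prod(y'_j-Qx''_i),$$
each product being over all pairs. This operation is associative and commutes with the Hecke operators on each factor. It maps $J_{a,b}\otimes J_{n-a,m-b}$ to $J_{n,m}$, because one of the displayed linear factors vanishes on any locus~\eqref{eq:wheels} that involves both groups. The substitution $(x;y)\mapsto(y;Qx)$ exchanges $J_{n,m}$ with $J_{m,n}$, exchanges the two Hecke actions, and preserves $*$ up to powers of $Q$. This is what we mean by symmetry below.

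\begin{lemma} \label{lemma:recursion}
For $n\geq1$ we have $J_{n,m}=J_{1,0}*J_{n-1,m}+\CH_m^y(J_{1,1}*J_{n-1,m-1})$.
\end{lemma}
\begin{proof}
Let $f\in J_{n,m}$. If $f$ vanishes on $x_1=y_j$ for every $j$, then $f\in J_{1,0}*J_{n-1,m}$. Otherwise let $j$ be the largest index for which it does not. By the choice of $j$ and by~\eqref{eq:wheels},
$$f|_{x_1=y_j}=g\prod_{j'>j}(y_j-y_{j'})\prod_{j'<j}(y_{j'}-Qy_j)\prod_{i>1}(y_j-Qx_i),$$
where $g$ is a Laurent polynomial in $y_j$ with coefficients in the wheel ideal of the remaining variables. Regard $g$ as an element of $J_{1,1}\otimes J_{n-1,m-1}$, and let $h$ be its image under $*$.

Expand $D=(T^y_{j-1}+1)\cdots(T^y_1+1)$ as a combination of permutations $w$, with coefficients rational in $y$. All of these satisfy $w(1)\leq j$. Equality holds only for $w=s_{j-1}\cdots s_1$, whose coefficient is $\prod_{j'<j}(y_{j'}-Qy_j)/(y_j-y_{j'})$. Moreover $wh$ vanishes on $x_1=y_{j'}$ unless $j'=w(1)$. So $f-Dh$ vanishes on $x_1=y_{j'}$ for all $j'\geq j$, and we conclude by induction on $j$.
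\end{proof}

The element $b_{k,l}=\Delta_k(x)\Delta_l(y)$ lies in $J_{k,l}$. Inside $J=J_{n,m}$, put
$$J^{k,l}=(Z^x_kZ^y_l\,b_{k,l})*J_{n-k,m-l},$$
with the convention that this is zero if $k>n$ or $l>m$.

\begin{lemma} \label{lemma:raising}
We have:
\begin{enumerate}
\item $J^{k,l}\subseteq S^x_kJ\cap S^y_lJ$;
\item $E^x_kJ^{k,l}\subseteq\CH^y_m(J^{k+1,l}+J^{k+1,l+1})$ for $k<n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) it suffices to show that $b_{k,l}$ lies in $S^x_kJ_{k,l}\cap S^y_lJ_{k,l}$, and by symmetry we may assume $k\geq l$. The product of $l$ copies of $1\in J_{1,1}$ is
$$\kappa=\prod_{i<j\leq l}(x_i-y_j)(y_i-Qx_j).$$
(This is essentially the numerator of a specialization of the kernel of~\cite{MN}.) Put $f=\kappa*\prod_{l<i\leq k}x_i^{k-i}\in J_{k,l}$. It is a polynomial of degree less than $k$ in each $x_i$, so $\partial_{[k]}f$ does not depend on $x$. Evaluate it at $x_j=y_j/Q$ for $j\leq l$. Only the permutations fixing $1,\dots,l$ contribute, and their sum is a power of $Q$ times $\Delta_l(y)$. So $S^x_kf$ is a nonzero multiple of $b_{k,l}$.

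The case $k=l$, together with symmetry, shows that $S^x_l\kappa$ and $S^y_l\kappa$ are proportional. Hence $S^x_kf=E^x_{k-1}\cdots E^x_lS^x_lf$ is a multiple of $S^y_lE^x_{k-1}\cdots E^x_lf$. This proves (1).

For (2), apply Lemma~\ref{lemma:recursion} to $J_{n-k,m-l}$. It then suffices to consider $E^x_k(cb_{k,l}*h)$, with $c\in Z^x_kZ^y_l$ and $h$ in $J_{1,0}$ or $J_{1,1}$. Since $cb_{k,l}*h$ is in the image of $S^x_k$, this element has the form $gb_{k+1,l}$, with $g$ symmetric in $x_1,\dots,x_{k+1}$ and in $y_1,\dots,y_l$. If $h\in J_{1,0}$ we are done.

If $h\in J_{1,1}$, put $y=y_{l+1}$. By~\eqref{eq:wheels}, $g$ vanishes on the common zeros of
$$g_1=\prod_{i\leq k+1}(x_i-y)\qquad\text{and}\qquad g_2=\prod_{j\leq l}(y_j-Qy).$$
The ideal $(g_1,g_2)$ is radical, as one sees in the coordinates $x_i/y$ and $y_j/y$. By faithful flatness, $g=c_1g_1+c_2g_2$ with $c_1,c_2\in Z^x_{k+1}Z^y_l[y^{\pm1}]$. As $g_1b_{k+1,l}\in b_{k+1,l}*J_{0,1}$ and $g_2b_{k+1,l}=b_{k+1,l+1}$, claim (2) follows.
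\end{proof}

\begin{proposition} \label{prop:cosocle}
For simple modules $M$ over $\CH_n$ and $M'$ over $\CH_m$, the space $\Hom_{\CH_n\otimes\CH_m}(J_{n,m},M\otimes M')$ has dimension at most one.
\end{proposition}
\begin{proof}
We use induction on $n+m$, the case $n=m=0$ being trivial. Let $\phi$ be a nonzero homomorphism. As $J^{0,0}=J$, we can choose $(k,l)$ with $\phi(J^{k,l})\neq0$ and $k+l$ maximal. By Lemma~\ref{lemma:raising}, $\phi(J^{k,l})$ lies in $S_kM\otimes S_lM'$, and it is killed by $E^x_k$ if $k<n$. Applying a suitable linear form on $M'$, we get a submodule $V$ as in Lemma~\ref{lemma:hecke}. So $k=k(M)$, and by symmetry $l=k(M')$.

The pair $(k,l)$ thus does not depend on $\phi$. Therefore the linear map that sends $\phi$ to
$$J_{n-k,m-l}\rightarrow M^\flat\otimes(M')^\flat,\qquad g\mapsto\phi(b_{k,l}*g)$$
is injective. Since $S_1=1$ we have $k+l>0$, and the induction hypothesis applies.
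\end{proof}

We can now return to the modules of section~\ref{sec:families}.

\begin{proposition} \label{prop:wheel}
There is an isomorphism $\CB_{n,m}\cong J_{n,m}$ of $A$-modules under which $\End(\CP_n)$ and $\End(\CP'_m)$ act through surjections onto $\CH_n$ and $\CH_m$.
\end{proposition}
\begin{proof}
We first embed $\CB$ in $A$. By Proposition~\ref{prop:layers} and Lemma~\ref{lemma:matchings}, $\CB$ is filtered by the modules $A/\fq_f$, each occurring once, beginning with $B_0=A$. The Fourier transform identifies $\Omega$ with its twist by $g\mapsto{}^tg^{-1}$. So we can apply the same results to the twists of $\CP_n$ and $\CP'_m$ by this automorphism. By~\eqref{eq:pairing}, this gives a second filtration of $\CB$, with $y_{f(i)}-Qx_i$ in place of $x_i-y_{f(i)}$. As $Q\neq1$, the only prime ideal that occurs in both is zero. Hence $\CB$ is torsion-free.

Put $\Theta=\prod_{i,j}(x_i-y_j)$. Localizing at the primes of height one, we find that $\CB=\Theta^{-1}I_{n,m}$ inside the fraction field of $B_0=A$, for an ideal $I_{n,m}$ whose elements have no common factor.

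We next claim that
\begin{equation} \label{eq:products}
J_{1,0}*I_{n-1,m}\subseteq I_{n,m},\qquad J_{0,1}*I_{n,m-1}\subseteq I_{n,m}.
\end{equation}
Apply Proposition~\ref{prop:open}(1) over $A$, with $\pi_1=\CP$, $\pi_2=\CP_{n-1}$, $\sigma_2=\CP'_m$, and $\sigma_1$ of degree zero. Only $X_d$ is nonzero, and its coinvariants are killed by $h=\prod_j(x_1-y_j)$. The map $\theta:AI_{n-1,m}\rightarrow I_{n,m}$ is multiplication by a rational function $c$, and $hI_{n,m}\subseteq cA$. As the elements of $I_{n,m}$ have no common factor, $h/c$ lies in $A$. So $hAI_{n-1,m}\subseteq I_{n,m}$, which is the first inclusion. For the second, take $\sigma_1=\CP'$ and $\pi_1$ of degree zero. Then only $Y_d$ is nonzero, and its coinvariants are killed by $\prod_i(y_1-Qx_i)$.

Now consider the Hecke actions. They commute with symmetric functions, so they are determined by their restrictions to $B_0=\Wh(\CP_n)\otimes\Wh(\CP'_m)$, and they preserve $I_{n,m}$. By the Bernstein relation, the generator of $\End(\CP_2)$ acts on $\Wh(\CP_2)$ as $\gamma+\beta\partial_1$, for Laurent polynomials $\gamma$ and $\beta$. The quadratic relation forces $\beta\cdot s_1\beta$ to be a unit times $(x_1-q^tx_2)(x_2-q^tx_1)$. So $\beta$ is a unit times $x_1-ux_2$, with $u=q^{\pm t}$. Thus $\End(\CP_n)$ acts through the algebra generated by the $x_i^{\pm1}$ and the $(x_i-ux_{i+1})\partial_i$. The same holds for $\End(\CP'_m)$, with a constant $u'=q^{\pm t}$.

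Define an ideal $J'$ by the loci~\eqref{eq:wheels}, with $u$ in place of $Q$ in the first family and $u'$ in the second. As before, it is stable under both algebras. We claim that $I_{n,m}\subseteq J'$, and we may assume $n,m\geq1$. By the geometric lemma and projectivity, $r_{d,(n-1)d}\CP_n$ is a direct sum of copies of $\CP\otimes\CP_{n-1}$. Second adjointness gives
$$\Hom(\CP\otimes\CP_{n-1},r_{d,(n-1)d}\CP_n)=\Hom(\CP_{n-1}\times\CP,\CP_n)=\End(\CP_n).$$
So this Jacquet module is generated over $\End(\CP_n)$ by the image of one copy of $\CP\otimes\CP_{n-1}$, on whose first factor $x_n$ acts. The same is true of $\CP'_m$ and $y_1$. By~\eqref{eq:pairing}, $B_d/B_0$ is therefore generated over the Hecke algebras by elements killed by $x_n-y_1$. Since $\Theta/(x_n-y_1)$ lies in $J'$, we get $\Theta B_d\subseteq J'$. Each locus defining $J'$ lies on only one of the divisors $x_i=y_j$, so $\CB=B_d$ at its generic point, by Lemma~\ref{lemma:matchings}. The claim follows.

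By~\eqref{eq:products}, $I_{2,1}$ contains $(y_1-Qx_1)(y_1-Qx_2)$. This must vanish on $x_1=y_1=ux_2$, so $u=Q$. Next,
\begin{equation} \label{eq:unit}
J_{1,0}*J_{0,1}+J_{0,1}*J_{1,0}=(x_1-y_1,\,y_1-Qx_1)=J_{1,1}
\end{equation}
is the unit ideal. Thus $I_{1,1}$ contains $1$, and $I_{1,2}$ contains $y_1-Qx_1$, which forces $u'=Q$. Hence $I_{n,m}\subseteq J_{n,m}$. The reverse inclusion follows by induction on $n+m$ from Lemma~\ref{lemma:recursion}, \eqref{eq:products} and~\eqref{eq:unit}.
\end{proof}

\begin{corollary} \label{cor:residual}
Let $\pi$ and $\sigma$ be irreducible, with no $\nu$-stable representation in their cuspidal supports. Then $\mult(\pi,\sigma)\leq1$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:factor}, taking for $\CA$ the set of cuspidal representations with supercuspidal support in a given line. This reduces us to the case where both cuspidal supports lie in the line of $\rho$. For suitable $n$ and $m$, the spaces $M=\Hom(\CP_n,\pi)$ and $M'=\Hom(\CP'_m,\sigma')$ are simple right modules, by Theorem~\ref{thm:types}. By functoriality, a linear form on $B(\pi,\sigma')$ gives a map of left modules $\CB_{n,m}\rightarrow M^*\otimes(M')^*$. This map determines the form, because $B$ is right exact and $\pi,\sigma'$ are quotients of $\CP_n,\CP'_m$. Now use Propositions~\ref{prop:cosocle} and~\ref{prop:wheel}.
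\end{proof}

\section{The multiplicity formula} \label{sec:formula}

We now combine the preceding sections. For partitions $\lambda$ and $\mu$, and any $N>|\lambda|,|\mu|$, put
$$c(\lambda,\mu)=\dim\Hom_{\GL_{N-1}}(L(\lambda),L(\mu)),$$
where $L(\lambda)$ is the simple $\GL_N$-module over $R$ of highest weight $\lambda$. This number depends only on $\lambda$, $\mu$ and $\ell$.

\begin{theorem} \label{thm:main}
Let $\pi$ and $\sigma$ be irreducible representations of any degrees, factored as in~\eqref{eq:factor}. Then
$$\mult(\pi,\sigma)=\mult(\pi_0,\sigma_0)\prod_{\rho\in\CS}c(\lambda_\rho(\pi),\lambda_\rho(\sigma)),\qquad\mult(\pi_0,\sigma_0)\in\{0,1\}.$$
In particular, if $\pi$ has degree $n+1$, $\sigma$ has degree $n$, and $\Hom_{G_n}(\pi,\sigma)$ is nonzero, then
$$\dim\Hom_{G_n}(\pi,\sigma)=\prod_{\rho\in\CS}c\bigl(\lambda_\rho(\pi),\lambda_\rho(\nu^{-1/2}\sigma)\bigr).$$
\end{theorem}
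\begin{proof}
Apply Proposition~\ref{prop:factor} with $\CA=\CA_\rho$, for each of the finitely many $\rho$ that occur. This gives $\mult(\pi,\sigma)=\mult(\pi_0,\sigma_0)\prod_\rho\mult(\pi_\rho,\sigma_\rho)$. The first factor is at most one by Corollary~\ref{cor:residual}, and the others are computed by Theorems~\ref{thm:schur} and~\ref{thm:stable}. The last statement follows from Lemma~\ref{lemma:corank}.
\end{proof}

\begin{corollary} \label{cor:one}
Suppose $q\equiv1$ modulo $\ell$, and take $q^{1/2}=1$. For all irreducible $\pi$ of degree $n+1$ and $\sigma$ of degree $n$,
$$\dim\Hom_{G_n}(\pi,\sigma)=\prod_\rho c(\lambda_\rho(\pi),\lambda_\rho(\sigma)),$$
where $\rho$ runs over the supercuspidal representations.
\end{corollary}
\begin{proof}
Here $\nu$ is trivial. So $\CS$ is the set of supercuspidal representations, and $\pi_0$ and $\sigma_0$ have degree zero.
\end{proof}

\begin{proposition} \label{prop:count}
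We have
$$c(\lambda,\mu)\leq\prod_{i\geq1}\max\bigl(0,\ 1+\min(\lambda_i,\mu_i)-\max(\lambda_{i+1},\mu_{i+1})\bigr),$$
with equality if $\ell>|\lambda|,|\mu|$.
\end{proposition}
\begin{proof}
The module $L(\lambda)$ is a quotient of the Weyl module $V(\lambda)$, and $L(\mu)$ is a submodule of the induced module $H^0(\mu)$, with equality in both cases if $\ell>|\lambda|,|\mu|$. The restriction of $V(\lambda)$ to $\GL_{N-1}$ is filtered by the Weyl modules $V(\eta)$ with $\lambda_i\geq\eta_i\geq\lambda_{i+1}$ for all $i$, each occurring once. The dual statement holds for $H^0(\mu)$. By~\cite{J}, II.4.13, the dimension of $\Hom_{\GL_{N-1}}(V(\lambda),H^0(\mu))$ is the number of $\eta$ that occur in both filtrations. This is the stated product.
\end{proof}

\begin{remark}
Comparing central characters shows that the degree of a $\nu$-stable cuspidal representation is divisible by the order $e$ of $q$ modulo $\ell$. So if $n+1<e\ell$, Proposition~\ref{prop:count} evaluates every factor in the formula for $\dim\Hom_{G_n}(\pi,\sigma)$. These are the numbers that arise from Pieri's rule in~\cite{Dr}. For smaller $\ell$ the inequality can be strict, as the examples below show.
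\end{remark}

\begin{example} \label{ex:generic}
Let $\pi$ and $\sigma$ be generic, with $\ell$ arbitrary. Then $\pi_0$ and $\sigma_0$ are generic, and the leading coefficient at $z=1$ of the zeta integrals of~\cite{KM} shows that $\mult(\pi_0,\sigma_0)=1$. The partitions $\lambda_\rho(\pi)=(a)$ and $\lambda_\rho(\sigma)=(b)$ have at most one part. Let $a_{\rho,i}$ and $b_{\rho,i}$ be the digits of $a$ and $b$ in base $\ell$. By Steinberg's tensor product theorem, $L((a))$ is the tensor product of the $i$th Frobenius twists of the symmetric powers of degrees $a_{\rho,i}$. Its restriction to $\GL_{N-1}$ is therefore the direct sum of the simple modules $L((a'))$ for which each digit of $a'$ is at most the corresponding digit of $a$. Hence
$$\mult(\pi,\sigma)=\prod_{\rho\in\CS}\prod_{i\geq0}\bigl(1+\min(a_{\rho,i},b_{\rho,i})\bigr).$$
For instance, if $q\equiv1$ modulo $\ell$ and $\ell>n+1$, the space of $G_n$-maps from the Steinberg representation of $G_{n+1}$ to that of $G_n$ has dimension $n+1$.
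\end{example}

\begin{example}
Let $q\equiv1$ modulo $\ell$, with $q^{1/2}=1$, and let $\sigma$ be the trivial representation of $G_n$. This is the case left open in~\cite{SV}. The only nonempty partition attached to $\sigma$ is $\lambda_{\mathbf 1}(\sigma)=(1^n)$, for the trivial character $\mathbf 1$ of $F^\times$. The number $c(\lambda,\emptyset)$ is $1$ if $\lambda$ has at most one part, and $0$ otherwise. So $\pi$ can carry a $G_n$-invariant linear form only if $\pi_\rho$ is generic for all $\rho\neq\mathbf 1$. In that case the space of such forms has the dimension of
$$\Hom_{\GL_{N-1}}\bigl(L(\lambda_{\mathbf 1}(\pi)),\ {\textstyle\bigwedge^{n}}R^{N-1}\oplus{\textstyle\bigwedge^{n-1}}R^{N-1}\bigr).$$
For $n=1$ this is two-dimensional exactly when $\pi=\mathbf 1\times\chi$ with $\chi\neq\mathbf 1$, or when $\ell>2$ and $\pi$ is the Steinberg representation. This agrees with the direct computation in~\cite{SV}.
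\end{example}

\end{document}
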